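\documentclass[11pt]{amsart}
\usepackage[marginratio=1:1,height=620pt,width=420pt]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\dist}{dist}

\title[Stationary Navier-Stokes equations with critical forces]{Regular solutions of the stationary Navier-Stokes equations with critical forces in dimensions $n\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a pointwise interior estimate for the stationary Navier-Stokes equations with an arbitrarily large force in the scale-invariant space $L^{n/3,\infty}$, $n\geq5$. In any open subset of $\R^5$ or $\R^6$, it yields a weak solution which belongs to $W^{2,q}_{\loc}$ wherever the force belongs to $L^q_{\loc}$, $q\ge n/3$. In particular, the singular set is empty if $q>n/2$. In $\R^n$, for every $n\ge5$ and every $f\in L^{n/3,\infty}$, it yields a solution with $|u|^4\le C\M(|f|^{4/3})$, where $\M$ is the maximal operator. We also show that the energy controls the interior regularity of smooth solutions only for $n\le6$, and we exhibit a singular suitable weak solution with zero force in every dimension $n\ge8$.
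\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
We consider the stationary Navier-Stokes equations
\begin{equation}\label{NS}
-\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \divr u=0
\end{equation}
in dimensions $n\ge5$, where the Dirichlet energy is supercritical. A point is called singular if $u$ is not essentially bounded in any neighbourhood of it. Smooth solutions satisfy the local energy equality
\begin{equation}\label{LE}
2\int|\nabla u|^2\phi=\int|u|^2\Delta\phi+\int(|u|^2+2p)\,u\cdot\nabla\phi+2\int f\cdot u\,\phi,\qquad\phi\in C_c^\infty .
\end{equation}
A weak solution is suitable if \eqref{LE} holds with ``$\le$'' for $\phi\ge0$. Suitable weak solutions are partially regular, by Struwe \cite{St88} for $n=5$ and by Dong and Strain \cite{DS} for $n=6$. In dimension $6$ their construction is obstructed by the noncompactness of $H^1\hookrightarrow L^3$. Wu \cite{Wu} therefore added defect measures to the local energy inequality. He proved that for every solenoidal $f\in L^{3/2}(\R^6)\cap L^q_{\loc}(\R^6)$, $q>3$, there is a weak solution whose singular set has finite $2$-dimensional Hausdorff measure.

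Our first theorem removes both the singular set and the defect measures, in any domain, and it reaches the scale-invariant exponent $q=n/3$. Let $\mathcal V(\Omega)$ be the completion of the solenoidal fields in $C_c^\infty(\Omega)$ under the norm $\|\nabla u\|_{L^2}$.

\begin{theorem}\label{thm:domain}
Let $n\in\{5,6\}$, let $\Omega\subset\R^n$ be any open set and let $f\in L^{2n/(n+2)}(\Omega)$. Then \eqref{NS} has a distributional solution $(u,p)$ with $u\in\mathcal V(\Omega)$ and $\int|\nabla u|^2\le\int f\cdot u$, such that the following hold for every open set $U\subset\Omega$.
\begin{enumerate}
\item[(a)] If $f\in L^{n/3,\infty}_{\loc}(U)$, then $u\in L^{n,\infty}_{\loc}(U)$ and \eqref{LE} holds in $U$.
\item[(b)] If $f\in L^q_{\loc}(U)$ with $n/3\le q<\infty$, then $u\in W^{2,q}_{\loc}(U)$ and $p\in W^{1,q}_{\loc}(U)$.
\end{enumerate}
In particular, $u$ has no singular points in $\Omega$ if $f\in L^q_{\loc}(\Omega)$ with $q>n/2$.
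\end{theorem}

For $n=6$ the last assertion is the range $q>3$ of \cite{Wu}, and (b) holds for all $q\ge2$. The condition $q>n/2$ for boundedness is sharp, see Remark \ref{rem:sharp}. Our solution comes from a different approximation than that of \cite{Wu}, and we make no claim about the solutions constructed there.

Regular solutions for large forces have been constructed under stronger assumptions on $f$. Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR94a,FR94b,FR96} obtained interior regularity in bounded domains of dimensions $5$ and $6$ for bounded forces. Struwe \cite{St95} treated $\R^5$, and the periodic problem was studied in \cite{St95,FR95}. Li and Yang \cite{LY} treated bounded, compactly supported forces in $\R^n$ for $5\le n\le15$. Recently, Wang and Yang \cite{WY} removed the restriction $n\le15$, in $\R^n$ and on the torus, and allowed $f\in L^\infty\cap L^{2n/(n+2)}(\R^n)$. Ma \cite{Ma} simplified their proof for compactly supported forces. At the critical scaling, existence is known for small data (see for instance \cite{FS}), and for $(-3)$-homogeneous forces which are Lipschitz on the unit sphere \cite{BGLWX,GLWXa,Ma}. Our second theorem requires no boundedness, smallness or homogeneity. We write $\M$ for the centred Hardy-Littlewood maximal operator.

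\begin{theorem}\label{thm:whole}
Let $n\ge5$ and $\|f\|_{L^{n/3,\infty}(\R^n)}\le K$. Then \eqref{NS} has a distributional solution in $\R^n$ with
\begin{equation}\label{pointwise}
|u|^4\le C(n,K)\,\M\big(|f|^{4/3}\big)\quad\text{almost everywhere.}
\end{equation}
It satisfies $u\in L^{n,\infty}$ and $\nabla^2u,\nabla p\in L^{n/3,\infty}$, and it has properties {\rm(a)} and {\rm(b)} for every open $U\subset\R^n$. Moreover,
\begin{equation}\label{maxreg}
\|\nabla^2u\|_{L^q}+\|\nabla p\|_{L^q}\le C(n,q,K)\,\|f\|_{L^q}\qquad\text{for all }4/3<q<\infty,
\end{equation}
and $\nabla u\in L^2$ if $f\in L^{2n/(n+2)}$.
\end{theorem}

Since $L^\infty\cap L^{2n/(n+2)}\subset L^{n/3}$, this covers the whole-space forces of \cite{LY,WY}. It also covers all forces with $|f|\le K|x|^{-3}$, for which \eqref{pointwise} gives $|u|\le C|x|^{-1}$.

Both theorems follow from one a priori estimate. By a smooth solution in a ball, we mean that $u,p,f$ are smooth on its closure.

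\begin{theorem}\label{thm:interior}
Let $n\ge5$ and $s>\frac{n-1}2$. If $(u,p)$ is a smooth solution in $B_2$ with
\begin{equation}\label{data}
\|u\|_{L^s(B_2)}+\|f\|_{L^{n/3,\infty}(B_2)}\le\Lambda,
\end{equation}
then $|u|^4\le C(n,s,\Lambda)\big(1+\M(|f|^{4/3}\one_{B_2})\big)$ in $B_1$.
\end{theorem}

This may be compared with the regularity criterion $u\in L^s$, $s\ge4$, $s>n/2$, for weak solutions in \cite{FR98}.

The proof uses the head pressure $\theta=\frac12|u|^2+p$. Its maximum principle, the weighted identities for the pressure and the duality argument for the drift operator go back to Frehse and R\r{u}\v{z}i\v{c}ka and to Struwe. Closing a sublinear estimate for the critical Morrey norm $A$ of $u$ is the strategy of \cite{WY}, and our degree argument follows \cite{LY}. The pressure identity makes a weighted kinetic energy $\Psi(\rho)$ increasing in the radius $\rho$, up to an error caused by the force. For a critical force this error is not summable over dyadic scales. The new step is to evaluate the identity only at a radius where $\Psi$ is maximal, and to show that there the viscosity forces its positive terms to be at least of order $A^{4/3}$. A capacity argument bounds the error by $A^\gamma$ with $\gamma<4/3$, and this bounds $A$.

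\subsection{Comparison with dimensions $n\ge7$}
The energy controls an admissible norm $L^s$ in Theorem \ref{thm:interior} precisely when $n\le6$. This restriction is a property of the equations.

\begin{theorem}\label{thm:counter}
Write $x=(y,z)\in\R^{n-1}\times\R$.
\begin{enumerate}
\item[(i)] Let $n\ge7$. There are smooth solutions $(u_\delta,p_\delta)$ in $B_2$, $0<\delta<1$, with forces $f_\delta$, such that $u_\delta$ is bounded in $H^1(B_2)$, both $u_\delta$ and $f_\delta$ are bounded in $L^q(B_2)$ for every $q<\frac{n-1}2$, and $\|u_\delta\|_{L^{n,\infty}(B_1)}\to\infty$ as $\delta\to0$.
\item[(ii)] Let $n\ge8$ and $c=\frac{2(n-5)}{n-1}$. Then
\[
u=\frac{c}{|y|^2}\big(y,\,-(n-3)z\big),\qquad p=\frac{c\,(2n-6-c)}{2|y|^2}
\]
is a distributional solution in $\R^n$ with $f=0$, $u\in H^1_{\loc}\cap L^3_{\loc}$ and $p\in L^{3/2}_{\loc}$. It satisfies \eqref{LE}, and every point of the line $\{y=0\}$ is singular.
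\end{enumerate}
\end{theorem}

Since $\frac n3<\frac{n-1}2$, part (i) shows that for $n\ge7$ the exponent $\frac{n-1}2$ in Theorem \ref{thm:interior} cannot be lowered, and that $L^s$ cannot be replaced by $H^1$. Part (ii) shows that suitable weak solutions need not be regular if $n\geq8$. In contrast, line singularities with $|u|\le C|y|^{-1}$ are removable \cite{GLWXb}.

Three questions remain open here: interior regularity for the Dirichlet problem when $n\ge7$, regularity up to the boundary, and regularity of \emph{all} suitable weak solutions when $5\le n\le7$. By Theorem \ref{thm:counter}, the first cannot be settled by an interior estimate in terms of the energy and the critical norm of $f$.

In Section \ref{sec:existence} we deduce Theorems \ref{thm:domain} and \ref{thm:whole} from Theorem \ref{thm:interior}. Section \ref{sec:regularity}, which does not use Section \ref{sec:existence}, proves Theorem \ref{thm:interior}. Section \ref{sec:counter} contains the examples.

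\section{Existence of regular solutions}\label{sec:existence}

In this section we assume Theorem \ref{thm:interior}. We use the interior regularity of the Stokes system in the following form (see \cite{Ga}). Suppose that $-\Delta u+\nabla p=g+\divr F$ and $\divr u=0$ in distributions, with $g\in L^q_{\loc}$, $F\in L^r_{\loc}$, $1<q,r<\infty$ and $\frac1q-\frac1n\le\frac1r$. Then $u\in W^{1,r}_{\loc}$ and $p\in L^r_{\loc}$. If $F=0$, then $u\in W^{2,q}_{\loc}$ and $p\in W^{1,q}_{\loc}$. We write $\jap x=(1+|x|^2)^{1/2}$.

\subsection{Penalized equations}

\begin{lemma}\label{lem:global}
A smooth solution in $\R^n$ with $u\in L^{n-1}(\R^n)$ and $\|f\|_{L^{n/3,\infty}}\le K$ satisfies \eqref{pointwise}.
\end{lemma}

\begin{proof}
The field $Ru(Rx)$ is a solution with force $R^3f(Rx)$, which has the same $L^{n/3,\infty}$ norm as $f$. Its $L^{n-1}$ norm tends to $0$ as $R\to\infty$. For large $R$, Theorem \ref{thm:interior} with $s=n-1$ and $\Lambda=K+1$ therefore gives $|u|^4\le C(n,K)(R^{-4}+\M(|f|^{4/3}))$ in $B_R$. Let $R\to\infty$.
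\end{proof}

\begin{lemma}\label{lem:penalized}
Let $f\in C_c^\infty(\R^n)$ and $0\le\beta\in C_c^\infty(\R^n)$, with $\beta=0$ if $n\ge7$. Then there is a smooth solution of
\[
-\Delta u+(u\cdot\nabla)u+\nabla p=f-\beta u,\qquad\divr u=0\qquad\text{in }\R^n
\]
with $u=O(\jap x^{2-n})$ and $\int(|\nabla u|^2+\beta|u|^2)=\int f\cdot u$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the Banach space of continuous fields with finite norm $\sup\jap x^{5/4}|u|$. Let $\mathcal U$ be the fundamental tensor of the Stokes system, and put
\[
T_\lambda u=\lambda\,\mathcal U*(f-\beta u)-\partial_j\mathcal U*(u_ju),\qquad0\le\lambda\le1 .
\]
Recall that $\int|x-y|^{1-n}\jap y^{-b}dy\le C\jap x^{1-b}$ for $1<b<n$. Thus $T_\lambda$ maps bounded subsets of $\mathcal X$ to locally equicontinuous families which are uniformly $O(\jap x^{-3/2})$. So $T_\lambda$ is a continuous compact homotopy on $\mathcal X$.

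Let $u=T_\lambda u$ and $g=\lambda(f-\beta u)$. Then $u$ solves \eqref{NS} with force $g$ and pressure $p=(-\Delta)^{-1}(\partial_i\partial_j(u_iu_j)-\divr g)$. It is bounded, hence smooth. The convolution bound improves any decay rate $b>1$ of $u$ to $\min\{2b-1,n-2\}$, so $u=O(\jap x^{2-n})$. Hence $u,p\in L^2$, and \eqref{LE} with cut-off functions tending to $1$ gives
\[
\int(|\nabla u|^2+\lambda\beta|u|^2)=\lambda\int f\cdot u .
\]
This bounds $u$ in $L^{2n/(n-2)}$. Since $\frac n3\le\frac{2n}{n-2}$ whenever $\beta\neq0$, it also bounds $g$ in $L^{n/3}$. Lemma \ref{lem:global} now gives
\[
|u|^4\le C\M(|g|^{4/3})\le C(1+\|u\|_{L^\infty})^{4/3}\jap x^{-n},
\]
with $C$ depending only on $n,f,\beta$. This bounds $\|u\|_{L^\infty}$, and then $\|u\|_{\mathcal X}$, because $n/4\ge5/4$.

The only fixed point of $T_0$ is $0$. It has index $1$, since $\|T_0u\|_{\mathcal X}\le C\|u\|_{\mathcal X}^2$. By the homotopy invariance of the Leray-Schauder degree, $T_1$ has a fixed point.
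\end{proof}

\subsection{Passing to the limit}

\begin{lemma}\label{lem:upgrade}
Let $(u,p)$ be a distributional solution in $U$ with $f\in L^{n/3,\infty}_{\loc}(U)$. Suppose that near each point of $U$ we have $|u|^4\le C(1+\M(|f|^{4/3}\one_B))$ almost everywhere, for some constant $C$ and some ball $B\Subset U$. Then {\rm(a)} and {\rm(b)} hold.
\end{lemma}

\begin{proof}
As $n/4>1$, the operator $\M$ is bounded on $L^{n/4,\infty}$. Hence $u\in L^{n,\infty}_{\loc}\subset L^4_{\loc}$. Stokes regularity with $F=-u\otimes u$ gives $u\in H^1_{\loc}$ and $p\in L^2_{\loc}$. So $u\phi$ is an admissible test function, and \eqref{LE} follows.

If $f\in L^q_{\loc}$ with $q\ge n/3$, then likewise $u\in L^{3q}_{\loc}$. Since $\frac1q-\frac1n\le\frac2{3q}$, we get $\nabla u\in L^{3q/2}_{\loc}$. Thus $(u\cdot\nabla)u\in L^q_{\loc}$, which gives (b).
\end{proof}

Let $\varrho_k$ be standard mollifiers, and put $f_k=(f\one_{B_k})*\varrho_k$. The convolution of $\varrho_k$ with the normalized indicator of a ball is bounded by a constant times the normalized indicator of a concentric ball. Hence
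\begin{equation}\label{mollify}
\M(g*\varrho_k)\le C\M g\quad\text{for }g\ge0,\qquad\text{and}\qquad|f_k|^{4/3}\le|f|^{4/3}*\varrho_k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:whole}]
Let $(u_k,p_k)$ be given by Lemma \ref{lem:penalized} with force $f_k$ and $\beta=0$. Since $\|f_k\|_{L^{n/3,\infty}}\le CK$, Lemma \ref{lem:global} and \eqref{mollify} give $|u_k|^4\le C\M(|f|^{4/3})$. So $u_k$ is bounded in $L^{n,\infty}$.

We apply the weak-type estimates for Riesz potentials and singular integrals to $u_k=T_1u_k$. They bound $\nabla u_k$ and $p_k$ in $L^{n/2,\infty}$, and then $\nabla^2u_k$ and $\nabla p_k$ in $L^{n/3,\infty}$. A subsequence of $u_k$ converges in $L^2_{\loc}$ and almost everywhere, and the limit is a solution with the same bounds. Outside a ball, $f$ contributes only a locally bounded term to $\M(|f|^{4/3})$ inside that ball. So Lemma \ref{lem:upgrade} gives (a) and (b).

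Let $f\in L^q$ with $4/3<q<\infty$. The Calder\'on-Zygmund and Gagliardo-Nirenberg inequalities give
\begin{align*}
\|\nabla^2u_k\|_{L^q}+\|\nabla p_k\|_{L^q}&\le C\|f\|_{L^q}+C\|u_k\|_{L^{3q}}\|\nabla u_k\|_{L^{3q/2}}\\
&\le C\|f\|_{L^q}+C\|u_k\|_{L^{3q}}^{3/2}\|\nabla^2u_k\|_{L^q}^{1/2},
\end{align*}
where all norms are finite. The pointwise bound gives $\|u_k\|_{L^{3q}}^3\le C\|f\|_{L^q}$, so \eqref{maxreg} follows from Young's inequality. Finally, the energy identity gives $\|\nabla u_k\|_{L^2}\le C\|f\|_{L^{2n/(n+2)}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Extend $f$ by zero, so that $f_k\to f$ in $L^{2n/(n+2)}(\R^n)$. Let $\Omega_j\Subset\Omega$ be increasing open sets exhausting $\Omega$. Choose $0\le\beta_{j,k}\in C_c^\infty(\R^n\setminus\overline{\Omega_j})$ with $\beta_{j,k}\ge k$ on $\{x\in B_k:\dist(x,\Omega_j)\ge1/k\}$. Let $u_{j,k}$ be given by Lemma \ref{lem:penalized} for $f_k$ and $\beta_{j,k}$. Then
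\[
\int(|\nabla u_{j,k}|^2+\beta_{j,k}|u_{j,k}|^2)=\int f_k\cdot u_{j,k}\le C\|f\|_{L^{2n/(n+2)}}^2 .
\]
Suppose that $B=B_{3r}(x_0)\Subset\Omega$ and $f\in L^{n/3,\infty}(B)$. As $n\le6$, we have $\frac{n-1}2<3\le\frac{2n}{n-2}$. For large $j$ and $k$ we may thus apply Theorem \ref{thm:interior} with $s=3$ in $B_{2r}(x_0)$. Together with \eqref{mollify} it gives
\begin{equation}\label{localbound}
|u_{j,k}|^4\le C\big(1+\M(|f|^{4/3}\one_B)\big)\quad\text{in }B_r(x_0),
\end{equation}
with $C$ independent of $j$ and $k$.

As $k\to\infty$, a subsequence converges weakly in $\dot H^1$, strongly in $L^2_{\loc}$ and almost everywhere to a field $u_j$. This field vanishes outside $\overline{\Omega_j}$, so mollification shows that $u_j\in\mathcal V(\Omega)$. It satisfies \eqref{NS} against solenoidal test fields supported in $\Omega_j$. A subsequence of $u_j$ converges in the same way to some $u\in\mathcal V(\Omega)$, which satisfies \eqref{NS} against all solenoidal test fields in $\Omega$. De Rham's theorem provides $p$. The energy inequality and \eqref{localbound} are preserved by both limits, and Lemma \ref{lem:upgrade} applies. The last assertion follows from $W^{2,q}_{\loc}\subset L^\infty_{\loc}$ for $q>n/2$.
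\end{proof}

\begin{remark}\label{rem:sharp}
Let $v\in W^{2,n/2}$ be solenoidal, compactly supported and unbounded, and put $f=-\Delta v+(v\cdot\nabla)v\in L^{n/2}$. No solution $u$ with this force is locally bounded. Otherwise $u-v$ would solve the Stokes system with $g=0$ and $F=v\otimes v-u\otimes u\in L^r_{\loc}$ for all $r<\infty$, and $v$ would be bounded.
\end{remark}

\section{Regularity theory}\label{sec:regularity}

All solutions in this section are smooth. Unless indicated otherwise, $C$ and $N$ depend only on $n$ and on the Lebesgue exponents involved.

\subsection{Scaling invariance}
The equations are invariant under
\[
(u,p,f)\mapsto\big(ru(x_0+rx),\ r^2p(x_0+rx),\ r^3f(x_0+rx)\big).
\]
This scaling preserves the $L^{n/3,\infty}$ norm of $f$ and the quantities
\[
E(x,r):=r^{2-n}\int_{B_r(x)}|u|^2,\qquad[u]_U^2:=\sup_{x\in\R^n,\ r>0}r^{2-n}\int_{B_r(x)\cap U}|u|^2 .
\]

On a slightly smaller ball we may assume $\divr f=0$. Indeed, we multiply $f$ by a cut-off function, apply the Leray projection, and move the gradient part into the pressure. This increases the $L^{n/3,\infty}$ and $L^{4/3}$ norms of $f$ by at most a constant factor.

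Put $\omega_{ij}=\partial_iu_j-\partial_ju_i$, $|\omega|^2=\sum_{i<j}\omega_{ij}^2$ and $L=-\Delta+u\cdot\nabla$. If $\divr f=0$, then the pressure and the head pressure $\theta=\frac12|u|^2+p$ satisfy
\begin{equation}\label{head}
-\Delta p=\partial_i\partial_j(u_iu_j),\qquad L\theta=-|\omega|^2+f\cdot u .
\end{equation}

We use four known facts.
\begin{enumerate}
\item[(F1)] If $1\le\sigma<n/3$, then $\|f\|_{L^\sigma(\Sigma)}\le C|\Sigma|^{1/\sigma-3/n}\|f\|_{L^{n/3,\infty}(\Sigma)}$ for measurable $\Sigma$.
\item[(F2)] If $Z\ge0$ is bounded and $Z(r)\le\frac12Z(R)+Q(R-r)^{-N}$ for $r_0\le r<R\le r_1$, then $Z(r_0)\le C(N)Q(r_1-r_0)^{-N}$ \cite[Chapter V]{Gi}.
\item[(F3)] Let $1\le\sigma<2$, let $\mu$ be a measure with $\mu(B_r(x))\le Qr^{n-\sigma}$ for all balls, and let $w$ be Lipschitz with compact support. Then $\int|w|^\kappa d\mu\le CQ\|\nabla w\|_{L^2}^\kappa$ for $\kappa=\frac{2(n-\sigma)}{n-2}$ (Adams \cite{Ad}). If $\sigma=1$, then also $\int|w|\,d\mu\le CQ\|\nabla w\|_{L^1}$ (Meyers and Ziemer \cite{MZ}).
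\item[(F4)] For $g\in L^1$ we have $\M\big((\M g)^{1/2}\big)\le C(\M g)^{1/2}$ (Coifman and Rochberg \cite{CR}).
\end{enumerate}

\subsection{Technical lemmas}
The second estimate in the next lemma is a local form of Hedberg's inequality \cite{He}.

\begin{lemma}\label{lem:rep}
For a solution in $B=B_\ell(x)$ with $[u]_B\le A$,
\begin{align}
|u(x)|&\le C\fint_B|u|+C\int_B\Big(\frac{|u(y)|^2}{|x-y|^{n-1}}+\frac{|f(y)|}{|x-y|^{n-2}}\Big)dy,\label{rep1}\\
|u(x)|^2&\le CA\,\M(|\omega|\one_B)(x)+CA^2\ell^{-2}.\label{rep2}
\end{align}
\end{lemma}

\begin{proof}
By scaling, let $B=B_1$. Let $\Phi$ be the fundamental solution $c_n|y|^{4-n}$ of $\Delta^2$, multiplied by a function in $C_c^\infty(B_1)$ which equals $1$ near $0$. The field $X=\nabla\partial_k\Phi-e_k\Delta\Phi$ is solenoidal, with $|X|\le C|y|^{2-n}$ and $|\nabla X|\le C|y|^{1-n}$. Testing \eqref{NS} with $X$ and using $\divr u=0$ gives
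\[
\langle\Delta^2\Phi,u_k\rangle=\int(u_iu_j\partial_iX_j+f\cdot X).
\]
Since $\Delta^2\Phi$ is the Dirac mass plus a smooth function, \eqref{rep1} follows.

Next we test $\Delta u_j=\partial_i\omega_{ij}$ with the fundamental solution of $\Delta$, cut off at scale $t\le1$. This gives
\[
|u(0)|\le C\fint_{B_t}|u|+C\int_{B_t}\frac{|\omega|}{|y|^{n-1}}\le\frac{CA}t+Ct\,\M(|\omega|\one_B)(0).
\]
Minimizing over $t\in(0,1]$ yields \eqref{rep2}.
\end{proof}

\begin{lemma}\label{lem:pressure}
Let $(u,p)$ be a solution in $B_{3/2}$ with $\divr f=0$, and let $1<q<\infty$. After adding a constant to $p$,
\[
\|p\|_{L^q(B_1)}\le C\big(\|u\|^2_{L^{2q}(B_{3/2})}+\|u\|_{L^1(B_{3/2})}+\|f\|_{L^1(B_{3/2})}\big).
\]
\end{lemma}

\begin{proof}
The function $p_1=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j\one_{B_{3/2}})$ satisfies $\|p_1\|_{L^q}\le C\|u\|^2_{L^{2q}(B_{3/2})}$, and $p_2=p-p_1$ is harmonic in $B_{3/2}$. For a radial mollifier $\varrho$ supported in $B_{1/2}$, the mean value property gives, in $B_1$,
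\[
\nabla p_2=\varrho*\big(f+\Delta u-\divr(u\otimes u)-\nabla p_1\big).
\]
Moving the derivatives onto $\varrho$ bounds $\|\nabla p_2\|_{L^\infty(B_1)}$ as required.
\end{proof}

Several lemmas below use the following assumption.
\begin{equation}\label{H}\tag{H}
\begin{gathered}
(u,p)\text{ is a solution in }B_2,\qquad\divr f=0,\qquad A\ge1,\\
[u]_{B_2}\le A,\qquad K:=\|f\|_{L^{n/3,\infty}(B_2)}\le A .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:L4}
Under \eqref{H}, we have $\int_{B_r(x)\cap B_{3/2}}|u|^4\le CA^6r^{n-4}$ for all $x\in\R^n$ and $r>0$.
\end{lemma}

\begin{proof}
First consider a solution in $B_8$ with the same bounds, and put $Y=\int_{B_8}|u|^4$. Lemma \ref{lem:pressure} gives $\|\theta\|_{L^2(B_4)}\le C(Y^{1/2}+A)$, and (F1) gives $\|f\|_{L^{4/3}(B_8)}\le CA$. Hence \eqref{LE} yields
\[
\int_{B_2}|\nabla u|^2\le C(A^2+AY^{1/2}+AY^{1/4}).
\]
By \eqref{rep2} and the maximal theorem, for every $\eta>0$,
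\begin{equation}\label{L4step}
\int_{B_1}|u|^4\le CA^2\int_{B_2}|\nabla u|^2+CA^4\le\eta Y+C_\eta A^6 .
\end{equation}

Now assume \eqref{H}. Let $Z<\infty$ be the supremum of $r^{4-n}\int_{B_r(x)}|u|^4$ over all balls with $B_{16r}(x)\subset B_2$. For such a ball, $B_{8r}(x)$ is covered by $C$ balls of radius $r/2$ with centres in $B_{8r}(x)$, and these belong to the same family. So the rescaled form of \eqref{L4step} gives $Z\le C\eta Z+C_\eta A^6$, whence $Z\le CA^6$. This proves the claim for $r\le1/64$. For larger $r$, cover $B_{3/2}$ by balls of radius $1/64$.
\end{proof}

The next lemma is a local maximum principle. Part (ii) is known, as is the method of selecting good spheres; see \cite{FR96,BS,AD}. We include the proof because we need the dependence of the constants.

\begin{lemma}\label{lem:max}
Let $u$ be smooth and solenoidal on $\overline{B_1}$. Let $w\ge0$ be Lipschitz, with $Lw\le0$ weakly in $B_1$, and let $A,\Lambda\ge1$.
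\begin{enumerate}
\item[(i)] If $[u]_{B_1}\le A$, then $\sup_{B_{1/2}}w\le CA^n\int_{B_1}w$.
\item[(ii)] If $\|u\|_{L^s(B_1)}\le\Lambda$ with $s>\frac{n-1}2$, then $\sup_{B_{1/2}}w\le C\Lambda^N\int_{B_1}w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\frac12\le r<R\le1$ and $d=R-r$. We claim that
\begin{equation}\label{cacc}
\int_{B_r}|\nabla w|^2\le C(Q/d)^{b}\int_{B_R}w^2,
\end{equation}
with $(Q,b)=(A,2)$ in case (i), and with $Q=\Lambda$ and some $b=b(n,s)\ge2$ in case (ii).

In case (i), let $\phi$ be a cut-off function between $B_r$ and $B_R$. Testing with $\phi^4w$ gives
\[
\int|\nabla(\phi^2w)|^2\le Cd^{-2}\int_{B_R}w^2+Cd^{-1}\int|u|\phi^3w^2 .
\]
We have $\nabla(\phi^3w^2)=2\phi w\nabla(\phi^2w)-\phi^2w^2\nabla\phi$. So (F3) for $\mu=|u|\one_{B_1}dx$ gives
\[
\int|u|\phi^3w^2\le CA\Big(\|w\|_{L^2(B_R)}\|\nabla(\phi^2w)\|_{L^2}+d^{-1}\|w\|^2_{L^2(B_R)}\Big).
\]
Young's inequality yields \eqref{cacc}.

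In case (ii), testing with $w$ times radial cut-off functions gives, for almost every $t$,
\[
\int_{B_t}|\nabla w|^2\le\int_{\partial B_t}\big(w|\nabla w|+\tfrac12|u|w^2\big).
\]
Choose $t\in(r,R)$ such that the integrals of $|u|^s$, $w^2$ and $|\nabla w|^2$ over $\partial B_t$ are at most $4/d$ times their integrals over $B_R$. On $\partial B_t$ we have $\|w\|_{L^{2s/(s-1)}}\le C\|w\|_{H^1}^\alpha\|w\|_{L^2}^{1-\alpha}$ with $\alpha=\frac{n-1}{2s}<1$. By the inequalities of H\"older and Young,
\[
\int_{B_r}|\nabla w|^2\le\frac12\int_{B_R}|\nabla w|^2+C(\Lambda/d)^b\int_{B_R}w^2,
\]
and (F2) gives \eqref{cacc}.

The powers $w^k$, $k\ge1$, are also subsolutions and satisfy \eqref{cacc} with the same constant. Since $\sum_{j\ge0}(\frac{n-2}n)^j=\frac n2$, Moser's iteration gives $\sup_{B_r}w^2\le C(Q/d)^{nb/2}\int_{B_R}w^2$. Therefore
\[
\sup_{B_r}w\le\frac12\sup_{B_R}w+C(Q/d)^{nb/2}\int_{B_1}w,
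\]
and (F2) completes the proof.
\end{proof}

\subsection{Estimates for the head pressure}
Assume \eqref{H}. Let $h\in C^2(\overline{B_1})$ be the solution of
\[
Lh=|f||u|\ \text{ in }B_1,\qquad h=0\ \text{ on }\partial B_1 .
\]
It is nonnegative, and it bounds the part of $\theta$ produced by the force.

\begin{lemma}\label{lem:h}
There is $\gamma=\gamma(n)\in[1,\frac43)$ such that, under \eqref{H},
\[
\int_{B_1}h\le C\int_{B_1}|f||u|,\qquad\int_{B_r}h\le CKA^\gamma r^{n-2}\quad\text{for }0<r\le1 .
\]
\end{lemma}

\begin{proof}
Rescale $B_r$ to $B_1$. Then $h$ is defined in $B_R$, where $R=1/r$, and $u$ is defined in $B_{2R}$. Let $\psi\ge0$ solve $-\Delta\psi-u\cdot\nabla\psi=\one_{B_1}$ in $B_R$ with zero boundary values, and extend it by zero. With $\Sigma_t=\{\psi>t\}$,
\begin{equation}\label{dual}
\int_{B_1}h=\int_{B_R}|f||u|\psi=\int_0^\infty\int_{\Sigma_t}|f||u|\,dx\,dt .
\end{equation}

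\emph{Step 1: size of $\Sigma_t$.} The drift term vanishes when we test with a function of $\psi$. Put $\rho=t^{-1/(n-2)}$ and $w_t=\min\{\psi/t,1\}$. Testing with $w_t$ and using Sobolev's inequality, we get
\begin{equation}\label{capacity}
\int|\nabla w_t|^2\le C\rho^{n-2},\qquad|\Sigma_t|\le C\rho^n .
\end{equation}
Testing with $(\psi-t)_+$ gives $(t'-t)|\Sigma_{t'}|^{\frac{n-2}{2n}}\le C|\Sigma_t|^{\frac{n+2}{2n}}$ for $t'>t$. Together with $|\Sigma_1|\le C$, Stampacchia's iteration gives $\psi\le C_0(n)$. For $r=1$, this and \eqref{dual} prove the first assertion.

\emph{Step 2: location of $\Sigma_t$.} Let $2\le|y|<R$. The function $(\psi-t)_+$ is a subsolution for the drift $-u$ in $B_{|y|/2}(y)\subset B_{2R}\setminus B_1$. By Lemma \ref{lem:max}(i) and \eqref{capacity},
\[
\psi(y)\le t+C(A/|y|)^n\int(\psi-t)_+\le t+C(A/|y|)^nt^{-2/(n-2)} .
\]
The choice $t=(A/|y|)^{n-2}$ gives $\psi(y)\le C(A/|y|)^{n-2}$. By Step 1 this also holds for $|y|<2$. Hence $\Sigma_t\subset B_{CA\rho}\cap B_R$ for every $t>0$.

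\emph{Step 3: the velocity on $\Sigma_t$.} For $1\le\sigma_0<2$, the measure $|u|^{\sigma_0}\one_{B_R}dx$ satisfies the hypothesis of (F3) with $Q=CA^{\sigma_0}$. We apply (F3) to $w_t$, and we combine Step 2 with Lemma \ref{lem:L4}. This gives
\[
\int_{\Sigma_t}|u|^{\sigma_0}\le CA^{\sigma_0}\rho^{n-\sigma_0},\qquad\int_{\Sigma_t}|u|^4\le CA^6(A\rho)^{n-4}.
\]
For $0\le\lambda<1$ and $\sigma=(1-\lambda)\sigma_0+4\lambda$, H\"older's inequality yields
\[
\|u\|_{L^\sigma(\Sigma_t)}\le CA^\gamma\rho^{n/\sigma-1},\qquad\gamma=1+\frac{\lambda(n-2)}\sigma .
\]
We choose the parameters so that $\sigma>\frac n{n-3}$ and $\gamma<\frac43$, taking $\sigma_0$ close to $2$. For $n\ge7$ let $\lambda=0$. For $n=6$ let $\lambda>0$ be small. For $n=5$ let $\lambda$ be slightly larger than $\frac14$, so that $\gamma$ is close to $\frac{13}{10}$.

The conjugate exponent of $\sigma$ is less than $n/3$. So (F1) and \eqref{capacity} give
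\[
\int_{\Sigma_t}|f||u|\le CKA^\gamma\rho^{n-4}=CKA^\gamma t^{-\frac{n-4}{n-2}} .
\]
This is integrable over $0<t<C_0$, and \eqref{dual} gives the second assertion.
\end{proof}

Still assuming \eqref{H}, define
\[
S=\sup_{B_{1/2}}(\theta-h)_+,\qquad\zeta=h+S-\theta,\qquad P=S+\int_{B_1}(|u|^2+|p|).
\]
By \eqref{head}, the function $(\theta-h)_+\le\theta_+$ is a subsolution of $L$ in $B_1$, and
\begin{equation}\label{zeta}
\zeta\ge0,\qquad L\zeta\ge|\omega|^2\qquad\text{in }B_{1/2}.
\end{equation}
Fix a radial $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. For $0<\rho\le\frac14$, put
\[
\Psi(\rho)=\int\frac{\chi\,\rho^2|u|^2}{(\rho^2+|x|^2)^{n/2}},\qquad
D(\rho)=\int\frac{\chi\,\rho^2\big((x\cdot u)^2+\rho^2\zeta\big)}{(\rho^2+|x|^2)^{n/2+1}}\ge0 .
\]
A dyadic decomposition shows that
\begin{equation}\label{PsiE}
2^{-n/2}E(0,\rho)\le\Psi(\rho)\le CA^2 .
\end{equation}

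\begin{lemma}\label{lem:mono}
Assume \eqref{H}. For $0<\rho\le\frac14$,
\begin{equation}\label{mono}
\frac{\rho}{2n}\Psi'(\rho)\ge D(\rho)-\int_{B_1}\frac{\rho^4h}{(\rho^2+|x|^2)^{n/2+1}}-CP\rho^2 .
\end{equation}
Moreover, for every $\eta>0$ there are $c_\eta\in(0,\frac14)$ and $C_\eta$, depending only on $n$ and $\eta$, such that
\begin{equation}\label{diss}
\Psi(\rho)\le\eta A^2+C_\eta A\big(D(\rho)^{1/2}+D(\rho)^{3/4}\big)\qquad\text{for }\rho\le c_\eta .
\end{equation}
\end{lemma}

\begin{proof}
Write $r=|x|$, $u_r=u\cdot x/r$ and $k=\rho^2(\rho^2+r^2)^{-n/2}$. Then
\[
\rho\,\partial_\rho k=-(n-2)k-r\partial_rk,\qquad r\partial_rk=-\frac{nr^2k}{\rho^2+r^2},\qquad nk+r\partial_rk=\frac{n\rho^2k}{\rho^2+r^2}.
\]
The field $\chi kx$ is the gradient of a radial function in $C_c^\infty(B_{1/2})$. Testing the pressure equation in \eqref{head} with this function gives
\[
\int\chi\big(k|u|^2+r\partial_rk\,u_r^2+(nk+r\partial_rk)p\big)=-\int rk\,\partial_r\chi\,(u_r^2+p).
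\]
Substituting $p=\theta-\frac12|u|^2$ on the left, we obtain
\[
\frac\rho2\Psi'(\rho)=n\int\frac{\chi\,\rho^2\big((x\cdot u)^2-\rho^2\theta\big)}{(\rho^2+r^2)^{n/2+1}}-\int rk\,\partial_r\chi\,(u_r^2+p).
\]
Now $-\theta=\zeta-h-S$. Also $k\le C\rho^2$ on the support of $\nabla\chi$, and $\int\rho^4(\rho^2+r^2)^{-n/2-1}dx=C\rho^2$. This proves \eqref{mono}.

To prove \eqref{diss}, let $1\le R\le\ell$ and $\rho\le c_\eta:=1/(16\ell)$. Rescale $B_\rho$ to $B_1$, and write $D=D(\rho)$. In the new variables $\chi=1$ on $B_{4\ell}$, so
\begin{equation}\label{Dlocal}
\int_{B_{4\ell}}\big(\zeta+(x\cdot u)^2\big)\le C_\ell D .
\end{equation}
By \eqref{zeta}, we have $2L\sqrt{\zeta+\epsilon}\ge|\omega|^2/\sqrt{\zeta+\epsilon}$ for $\epsilon>0$. We test this with a \emph{radial} cut-off function between $B_{2\ell}$ and $B_{4\ell}$. The drift term then involves only the radial component of $u$, and
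\[
\int_{B_{2\ell}}\frac{|\omega|^2}{\sqrt{\zeta+\epsilon}}\le C_\ell\int_{B_{4\ell}}\sqrt{\zeta+\epsilon}\,\big(1+|x\cdot u|\big).
\]
By H\"older's inequality,
\[
\int_{B_{2\ell}}|\omega|^{4/3}\le\Big(\int_{B_{2\ell}}\frac{|\omega|^2}{\sqrt{\zeta+\epsilon}}\Big)^{2/3}\Big(\int_{B_{2\ell}}(\zeta+\epsilon)\Big)^{1/3}.
\]
Letting $\epsilon\to0$ and using \eqref{Dlocal}, we find $\|\omega\|_{L^{4/3}(B_{2\ell})}\le C_\ell(D^{1/2}+D^{3/4})$.

The region $|x|>R$ contributes at most $CA^2R^{-2}$ to $\Psi$. In $B_R$ we apply \eqref{rep2} with radius $\ell$, and then the maximal theorem in $L^{4/3}$. Altogether,
\[
\Psi(\rho)\le CA^2R^{-2}+CA^2R^n\ell^{-2}+C_RA\|\omega\|_{L^{4/3}(B_{2\ell})} .
\]
Choosing first $R$ and then $\ell$ large gives \eqref{diss}.
\end{proof}

\subsection{Interior estimates}
We first bound the critical Morrey norm.

\begin{proposition}\label{prop:morrey}
Under the assumptions of Theorem \ref{thm:interior}, with $\Lambda\ge1$, we have $[u]_{B_{3/2}}\le C\Lambda^N$.
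\end{proposition}

\begin{proof}
\emph{Step 1.} Suppose that $\divr f=0$, and put $A=\Lambda+[u]_{B_2}$, so that \eqref{H} holds. We claim that for every $\eta>0$,
\begin{equation}\label{key}
\sup_{\rho\le1/4}\Psi(\rho)\le2\eta A^2+C_\eta\Lambda^N,
\end{equation}
with $N$ independent of $\eta$. Normalize $p$ by Lemma \ref{lem:pressure} with $q=s/2>1$. Then $\int_{B_1}(|u|^2+|p|)\le C\Lambda^2$, and Lemma \ref{lem:max}(ii) applied to $(\theta-h)_+$ gives $P\le C\Lambda^N$.

Since $u$ is bounded, $\Psi(\rho)\to0$ as $\rho\to0$. So $\Psi$ attains its maximum over $(0,\frac14]$ at some $\rho_*$. If $\rho_*\ge c_\eta$, then $\Psi(\rho_*)\le C_\eta\Lambda^2$. Otherwise $\Psi'(\rho_*)=0$. By Lemma \ref{lem:h} and a dyadic decomposition, the integral in \eqref{mono} is at most $C\Lambda A^\gamma$. Hence
\[
D(\rho_*)\le C(\Lambda A^\gamma+\Lambda^N),
\]
and \eqref{diss} gives
\[
\Psi(\rho_*)\le\eta A^2+C_\eta\big(\Lambda^{3/4}A^{1+3\gamma/4}+\Lambda^NA\big).
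\]
Since $1+3\gamma/4<2$, Young's inequality proves \eqref{key}.

\emph{Step 2.} In general, we may assume $\divr f=0$ in $B_{7/4}$. Let $\frac32\le t<t'\le\frac74$, $d=(t'-t)/2$ and $x\in B_t$. After rescaling $B_{2d}(x)\subset B_{t'}$ to $B_2$, the bound \eqref{data} holds with $Cd^{-n}\Lambda$ in place of $\Lambda$. By \eqref{key} and \eqref{PsiE},
\[
E(x,r)\le C\eta[u]_{B_{t'}}^2+C_\eta(\Lambda/d)^N\qquad\text{for }r\le d/4 .
\]
For $r>d/4$ we have $r^{2-n}\int_{B_t}|u|^2\le Cd^{2-n}\Lambda^2$. Every ball meeting $B_t$ lies in a ball of twice the radius with centre in $B_t$. So for $\eta$ small enough,
\[
[u]_{B_t}^2\le\tfrac12[u]_{B_{t'}}^2+C\Lambda^N(t'-t)^{-N},
\]
and (F2) finishes the proof.
\end{proof}

Next we show that, once the Morrey norm is bounded, a small force at one scale gives a small velocity at a smaller scale.

\begin{proposition}\label{prop:small}
For $A\ge1$ and $\epsilon>0$ there are $\tau,\delta\in(0,1)$, depending only on $n,A,\epsilon$, with the following property. If a solution in $B_4$ satisfies
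\[
[u]_{B_4}\le A,\qquad\|f\|_{L^{n/3,\infty}(B_4)}\le A,\qquad\|f\|_{L^{4/3}(B_4)}\le\delta,
\]
then $E(0,\tau)\le\epsilon^2$.
\end{proposition}

\begin{proof}
After multiplying $A$ and $\delta$ by a constant, we may assume \eqref{H}. Lemma \ref{lem:L4}, Lemma \ref{lem:pressure} with $q=2$, and Lemma \ref{lem:max}(i) give $\|u\|_{L^4(B_1)}+P\le C_A$. Lemma \ref{lem:h} then gives $\int_{B_1}h\le C_A\delta$. Integrating \eqref{mono}, we find for $\tau\le\rho\le\rho_0\le\frac14$ that
\begin{equation}\label{integrated}
\Psi(\tau)+2n\int_\tau^\rho D(t)\frac{dt}t\le\Psi(\rho)+C_A(\rho_0^2+\delta\tau^{2-n}).
\end{equation}
Let $\epsilon'=\min\{1,2^{-n/2}\epsilon^2/4\}$ and $\eta=\epsilon'/A^2$. Fix $\rho_0\le c_\eta$ with $C_A\rho_0^2\le\epsilon'$. Once $\tau<\rho_0$ is chosen, we take $\delta$ with $C_A\delta\tau^{2-n}\le\epsilon'$.

By \eqref{integrated} with $\rho=\rho_0$ and \eqref{PsiE}, there is $\rho_1\in[\tau,\rho_0]$ with $D(\rho_1)\le CA^2/\log(\rho_0/\tau)$. If $\tau$ is small enough, \eqref{diss} gives $\Psi(\rho_1)\le2\epsilon'$. Then \eqref{integrated} with $\rho=\rho_1$ gives $\Psi(\tau)\le4\epsilon'$, and \eqref{PsiE} gives $E(0,\tau)\le\epsilon^2$.
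\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interior}]
By Proposition \ref{prop:morrey}, there is $A=A(n,s,\Lambda)\ge1$ which bounds both $[u]_{B_{3/2}}$ and $\Lambda$. On $B_{3/2}$ define
\[
G=\M(|f|^{4/3}\one_{B_2}),\qquad w(x)=G(x)^{1/4}+\big(\tfrac32-|x|\big)^{-1},\qquad\Theta=\sup_{B_{3/2}}\frac{|u|}w<\infty .
\]
It suffices to bound $\Theta$. Let $\epsilon\in(0,1)$, and let $\tau,\delta$ be given by Proposition \ref{prop:small}. Fix $x\in B_{3/2}$, and let $r\le c/w(x)$ with $c\le\frac14$. Then $B_{4r}(x)\subset B_{3/2}$ and
\[
r^{4-n}\int_{B_{4r}(x)}|f|^{4/3}\le Cr^4G(x)\le Cc^4 .
\]
Choose $c=c(n,\delta)$ so that $Cc^4\le\delta^{4/3}$. Proposition \ref{prop:small}, rescaled, then applies for all such $r$. Thus
\[
E(x,\rho)\le\epsilon^2\qquad\text{for all }\rho\le\ell:=c\tau/w(x).
\]
For these $\rho$, (F4) gives $\fint_{B_\rho(x)}w^2\le Cw(x)^2$. Therefore
\[
\fint_{B_\rho(x)}|u|^2\le C\min\{\epsilon^2\rho^{-2},\,\Theta^2w(x)^2\}.
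\]
Summing over $\rho=2^{-j}\ell$, $j\ge0$, we obtain
\[
\int_{B_\ell(x)}\frac{|u(y)|^2}{|x-y|^{n-1}}dy\le C\sum_\rho\rho\min\{\epsilon^2\rho^{-2},\Theta^2w(x)^2\}\le C\epsilon\Theta w(x).
\]
The other terms in \eqref{rep1} are bounded by $C/\ell$ and by $C\ell^2G(x)^{3/4}\le Cw(x)$. Hence
\[
\Theta\le C_1\epsilon\Theta+\frac C{c\tau},
\]
where $C_1$ depends only on $n$. Choosing $\epsilon\le1/(2C_1)$ gives $\Theta\le C(n,s,\Lambda)$.
\end{proof}

\section{Counterexamples in higher dimensions}\label{sec:counter}

Throughout, $m=n-1$, and we write $u=(V,W)\in\R^m\times\R$. The first example is a thin jet. Like the round jet of Schlichting \cite{Sc}, it solves the boundary layer equations exactly. The force consists of the terms which those equations neglect.

\begin{proof}[Proof of Theorem \ref{thm:counter}(i)]
Let $a=\frac m{m-2}$. Since $m\ge6$, we have $2\ge\frac{m+2}{m-2}$. So the Lane-Emden equation $-\Delta G=aG^2$ has a smooth positive radial solution $G(\xi)$ in $\R^m$ \cite[Section 9]{QS}. For $m=6$ we take $G=16(1+|\xi|^2)^{-2}$. In all cases $G$ is radially decreasing, and integrating the equation over balls gives $-G'\ge a|\xi|G^2/m$. Hence $G\le C\jap\xi^{-2}$, and interior elliptic estimates give $|\nabla^kG|\le C_k\jap\xi^{-2-k}$.

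We work in the ball of radius $2$ centred at $(0,3)$. Put
\[
\lambda=\delta^{-1}z^{1/(m-2)},\qquad\xi=\lambda y,\qquad V=\frac{\lambda G(\xi)}{m-2}\,\xi,\qquad W=-z\lambda^2G(\xi).
\]
For any smooth $F$ we have $\partial_z\big(\lambda^kF(\xi)\big)=\frac{\lambda^k}{(m-2)z}(kF+\xi\cdot\nabla F)$. It follows that
\begin{gather*}
\partial_zW=-\frac{\lambda^2}{m-2}(mG+\xi\cdot\nabla G)=-\divr_yV,\\
V\cdot\nabla_yW+W\partial_zW=az\lambda^4G^2=\Delta_yW,\\
-\Delta_yV+(V\cdot\nabla_y)V+W\partial_zV=\lambda^3R(\xi),
\end{gather*}
where $R$ is a smooth radial vector field with $|R|\le C\jap\xi^{-3}$. Thus $R=-\nabla\Pi$ for a smooth radial function $\Pi$ with $|\Pi|+|\xi||\nabla\Pi|\le C\jap\xi^{-2}$. With $p=\lambda^2\Pi(\xi)$, the pair $(u,p)$ solves \eqref{NS} with
\[
f=\big(-\partial_z^2V,\ \partial_zp-\partial_z^2W\big).
\]

In our ball $1\le z\le5$, so $\lambda$ is comparable to $\delta^{-1}$. Therefore
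\[
|u|+|f|\le C(\delta+|y|)^{-2},\qquad|\nabla u|\le C(\delta+|y|)^{-3}.
\]
This bounds $u$ and $f$ in $L^q$ for $q<m/2$, and it bounds $u$ in $H^1$ if $m\ge7$. If $m=6$, the explicit formula for $G$ gives $|\nabla u|\le C\delta^2(\delta+|y|)^{-5}$, which is again bounded in $L^2$.

Finally, $|W|\ge C^{-1}\delta^{-2}$ where $|y|<\delta$. So the $L^{n,\infty}$ norm of $u$ on the concentric unit ball is at least $C^{-1}\delta^{-2+(n-1)/n}$, which tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}(ii)]
Here $m\ge7$, $c=2(m-4)/m$, and
\[
V=c\nabla_y\log|y|,\qquad W=-c(m-2)z|y|^{-2},\qquad p=c(m-2)|y|^{-2}-\tfrac12|V|^2 .
\]
Let $y\ne0$. Then $\divr_yV=c(m-2)|y|^{-2}=-\partial_zW$. Since $V$ is a gradient independent of $z$,
\[
-\Delta V+(u\cdot\nabla)V=\nabla_y\big(-c(m-2)|y|^{-2}+\tfrac12|V|^2\big)=-\nabla_yp .
\]
Moreover $\partial_zp=0$, and by the choice of $c$,
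\[
u\cdot\nabla W=c^2m(m-2)\frac z{|y|^4}=2c(m-2)(m-4)\frac z{|y|^4}=\Delta W .
\]
So \eqref{NS} and \eqref{LE} hold with $f=0$ away from the axis.

On bounded sets $|u|+|p|\le C|y|^{-2}$ and $|\nabla u|\le C|y|^{-3}$. As $m\ge7$, this gives $u\in H^1_{\loc}\cap L^3_{\loc}$ and $p\in L^{3/2}_{\loc}$. Now multiply a test function by a cut-off function of $|y|/\epsilon$ which vanishes for $|y|\le\epsilon$ and equals $1$ for $|y|\ge2\epsilon$. The additional terms in the weak form of \eqref{NS} are $O(\epsilon^{m-5})$. In \eqref{LE}, the gradient of the cut-off function meets only the component $V=O(\epsilon^{-1})$, so the additional terms are $O(\epsilon^{m-6})$. Letting $\epsilon\to0$ shows that \eqref{NS} and \eqref{LE} hold in $\R^n$. Since $|u|\ge c/|y|$, every point of the axis is singular.
\end{proof}

\end{document}
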